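# A robust, adaptive and efficient reduction of heteroscedastic regression to Gaussian white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a transformation that turns a regression sample with unknown design and unknown, heteroscedastic, symmetric noise into Gaussian white noise with a known noise level. It is valid without noise moments, without a noise density, and without regularity of the design. For target functions of Hölder smoothness $\beta>d/2$, its total variation error tends to zero uniformly over all designs and all symmetric noises. The precision of the output attains asymptotically the design density times the Fisher information of the noise. We show that neither this precision nor the threshold $d/2$ can be improved. Above the threshold, every procedure for the Gaussian model thus has a robust version that adapts to the noise and keeps its constants for bounded losses. Below it, the output is still Gaussian, with a negligible error in the drift. As an application, we obtain honest confidence bands that adapt to the noise, the design and the smoothness. The main tool converts a bounded sample of unknown distribution into a normal variable with the same mean, with almost no loss in variance and an error that is exponentially small in a power of the sample size.

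## 1. Introduction

This paper gives a general method for adapting to the noise and the design distribution in heteroscedastic regression. Following Chichignoud and Lederer [8], we call this D-adaptation, and we call adaptation to the smoothness S-adaptation. Our method separates the two tasks. It transforms the data once into Gaussian white noise at the Fisher-efficient noise level. Any S-adaptive Gaussian procedure can be applied afterwards.

We begin with the related literature. Huber [14] proposed to select the contrast of an M-estimator by minimizing an estimate of its variance. Stone [22] showed that a center of symmetry can be estimated at the Fisher bound without knowing the noise, and [17] gives a pointwise analogue in nonparametric regression. Chichignoud and Lederer [8] combined Huber's proposal with Lepski's method. They obtained pointwise estimators that are D- and S-adaptive up to constant factors, with no moment conditions. They also asked for adaptive confidence bands in this model, and identified the lack of an explicit bias for M-estimators as the obstacle. Further robust methods for particular problems include the bandwidth selection in [9] and the signed rank tests in [21].

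A second line of work treats all decision problems at once, by comparing experiments. Gaussian regression is asymptotically equivalent to white noise for smoothness above $d/2$ [4, 20]; see [7] for unknown variances and [5] for the failure at the threshold. Grama and Nussbaum [13] proved equivalence for non-Gaussian noise in one dimension, with the Fisher information as precision, when the noise density is known and regular. For unknown noise, the closest results are those of Brown, Cai and Zhou [2] and Cai and Zhou [6]. They Gaussianize block medians for equispaced designs and identically distributed errors whose density $g$ is positive and regular at zero. The resulting precision is $4g(0)^2$, which can be arbitrarily smaller than the Fisher information. We know of no earlier reduction of nonparametric regression that attains the Fisher information for unknown noise, or that is valid for all symmetric noises and all designs.

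The idea is as follows. Divide the domain into boxes that contain polylogarithmically many observations. By symmetry, robust estimates from disjoint groups within a box are essentially unbiased. Their average is approximately normal, but the error of this approximation is too large to be summed over the boxes. It cannot be removed by a quantile transformation either, because the distribution is unknown. We use instead the identity
$$
\mathbb E\prod_{i=1}^{N}\Bigl(1-\frac{W_i\cdot\nabla}{\sqrt k}\Bigr)\varphi=\varphi\bigl(\cdot-\sqrt k\,\mathbb EW_1\bigr),\qquad N\sim\operatorname{Poisson}(k),
\tag{1.1}
$$
where $\varphi$ is the standard normal density and the $W_i$ are i.i.d. The random function on the left is computed from the data and has integral one. We prove that its negative part is exponentially small as soon as the second moment matrix of $W_1$ is strictly below the identity. Sampling from it therefore produces an almost exactly normal variable.

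Some ingredients of this device are known. Poisson products are standard unbiased estimators of exponentials [1]. Exact simulation from samples with an unknown mean is the subject of Bernoulli factories [16]. Signed kernels were used in [18] for reductions between known location families. The positivity estimate for (1.1), and the distribution-free Gaussianization that follows from it, are to our knowledge new.

The paper is organized as follows. Section 2 specifies the model and states the Gaussianization result (Theorem 1). Section 3 constructs the transformation and states its validity (Theorem 2), efficiency (Theorem 3) and optimality (Theorem 4). Section 4 derives D- and S-adaptive procedures, and Section 5 discusses the limitations. The proofs are in Section 6 and the Appendix.

## 2. Preliminary definitions and results

We observe i.i.d. pairs $(X_i,Y_i)$, $i=1,\dots,n$, with
$$
Y_i=f(X_i)+\varepsilon_i .
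\tag{2.1}
$$
The target function $f:[0,1]^d\to[-1,1]$ is measurable. The design points have a density $\mu$, and we write $\mu(B)=\int_B\mu$. Given $X_i=x$, the noise $\varepsilon_i$ has a distribution $G_x$ that is symmetric about zero. All of $f$, $\mu$ and $(G_x)$ are unknown, and nothing else is assumed unless stated. The model contains the noises $\sigma(X_i)\xi_i$ with i.i.d. symmetric $\xi_i$ and any measurable $\sigma$. It also contains symmetric contamination at a rate that depends on $x$. The law of the sample is denoted by $P_f$.

We write $|B|$ for volume, $\|\cdot\|$ for the operator norm, $\preceq$ for the order of symmetric matrices, and $\|\cdot\|_{\rm TV}$ for the total variation distance.

**Definition 1.** The Fisher information $I(G)\in(0,\infty]$ of a distribution $G$ is given by
$$
\frac1{I(G)}=\inf\Bigl\{\int\psi^2\,dG:\ \psi\in C_c^\infty(\mathbb R),\ \int\psi'\,dG=1\Bigr\}.
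$$

It is finite if and only if $G$ has an absolutely continuous density $g$ with $\int (g')^2/g<\infty$, and it then equals this integral [15, Theorem 4.2]. For symmetric $G$, the infimum may be restricted to odd $\psi$, since passing to the odd part preserves $\int\psi'dG$ and does not increase $\int\psi^2dG$.

**Definition 2.** For a bounded function $\lambda\ge0$, *white noise with drift $f$ and precision $\lambda$* is the process
$$
Z(h)=\int\sqrt{n\lambda}\,f\,h+\mathbb W(h),\qquad h\in L_2([0,1]^d),
$$
where $\mathbb W$ is standard Gaussian white noise. Its law is denoted by $Q_{f,\lambda}$.

A known precision can always be lowered. If $0\le\lambda'\le\lambda$ and $\mathbb W'$ is an independent white noise, then, with $0/0=0$,
$$
Z\bigl(h\sqrt{\lambda'/\lambda}\bigr)+\mathbb W'\bigl(h\sqrt{1-\lambda'/\lambda}\bigr)
\tag{2.2}
$$
has the law $Q_{f,\lambda'}$.

**Definition 3.** The Hölder class $\mathbb H(\beta,L)$ consists of the functions $f:[0,1]^d\to[-1,1]$ for which every $x$ admits a polynomial $P_x$ of degree less than $\beta$ with $|f(y)-P_x(y)|\le L|y-x|^\beta$ for all $y$. The *deficiency* of the regression experiment with respect to white noise is
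$$
\delta_n(\lambda)=\inf_T\sup_{f\in\mathbb H(\beta,L)}\|TP_f-Q_{f,\lambda}\|_{\rm TV},
$$
where the infimum is over all Markov kernels $T$, including those that depend on $\mu$ and $(G_x)$.

### 2.1. A first Gaussianization result

Fix $k\ge1$ and $\eta\in(0,1/4]$, and let $\varphi$ be the standard normal density on $\mathbb R^p$. Given vectors $W_1,W_2,\dots\in\mathbb R^p$, draw $N\sim\operatorname{Poisson}(k)$ independently, and put
$$
\xi_i=\frac{W_i}{\sqrt k},\qquad V=\sum_{i\le N}\xi_i\xi_i^\top,\qquad K=\prod_{i\le N}(1-\xi_i\cdot\nabla)\,\varphi .
\tag{2.3}
$$
The function $K$ is a polynomial times $\varphi$, and $\int K=1$. If $N\le(1+\eta)k$ and $V\preceq(1-\eta)\mathrm{Id}$, draw $Z_0$ from the density $K_+/\int K_+$. Otherwise, draw $Z_0$ from $\varphi$. This rule uses at most $(1+\eta)k$ of the vectors.

**Theorem 1.** *Let $W_1,W_2,\dots$ be i.i.d. with $|W_1|\le\Gamma$, where $\Gamma\ge1$, and $\mathbb EW_1W_1^\top\preceq(1-2\eta)\mathrm{Id}$. Then*
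$$
\bigl\|\mathcal L(Z_0)-\mathcal N(\sqrt k\,\mathbb EW_1,\mathrm{Id})\bigr\|_{\rm TV}\le C\eta^{-p/2}\exp\bigl(-c\,\eta^3(k/\Gamma^2)^{1/3}\bigr),
$$
*where $C,c>0$ depend only on $p$.*

**Remark 1.** The law of $W_1$ is unknown and may be discrete. After centering and scaling by a small pilot sample, the output has almost the variance of the sample mean. A small loss in variance thus replaces the polynomial error of the central limit theorem by an exponentially small one.

## 3. A D-adaptive transformation for fixed partitions

Fix a polynomial degree $r\ge0$ and set
$$
\ell=\log n,\qquad \omega=\log\log n,\qquad\eta=1/\omega,\qquad m=\lceil\ell^2\rceil .
$$
From now on, $n$ exceeds a threshold that depends only on $d$ and $r$. The constants $C,c$ also depend only on $d$ and $r$, unless we say otherwise.

Let $\mathcal B$ be a partition of $[0,1]^d$ into at most $n$ axis-parallel boxes. On a box $B$, let $U(x)\in\mathbb R^p$ list the tensor Legendre polynomials of total degree at most $r$, orthonormal for the uniform probability on $B$. Then $|U|\le C$. The approximation error on $B$ is
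$$
b_B=\min_\theta\sup_{x\in B}|f(x)-U(x)^\top\theta| .
$$

Fix a sequence $\psi_1=0,\psi_2,\dots$ of odd functions in $C_c^\infty(\mathbb R)$ that is dense among all such functions for the norm $\|\psi\|_\infty+\|\psi'\|_\infty$. Let $\Psi_n$ consist of those $\psi_j$ with $j\le\omega$ whose norm is at most $\omega$.

Let $\rho$ be the contrast with $\rho'=\arctan$ and $\rho(0)=0$. For a group of $m$ observations in $B$, write $U_i=U(X_i)$, and let $\hat\theta$ be the minimizer of $\sum_i\rho(Y_i-U_i^\top\theta)$ of smallest norm. For $\psi\in\Psi_n$, define the *group statistic* $W^\psi$ as the projection of
$$
\hat\theta+\frac1m\sum_iU_i\,\psi(Y_i-U_i^\top\hat\theta)
\tag{3.1}
$$
onto the centered ball of radius $3$.

### 3.1. The transformation

Each box $B$ is treated separately. Let $N_B$ be the number of its observations.

1. *Grouping.* If $N_B<\ell^8$, discard $B$. Otherwise, form $M=\lfloor N_B/m\rfloor$ groups of size $m$ in the order of the indices. The first $M_0=\lceil\eta M\rceil$ groups are the pilot groups. Discard $B$ unless the average of $U_iU_i^\top/(1+Y_i^2)$ over the pilot observations is $\succeq2\eta\,\mathrm{Id}$.

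2. *Choice of the score.* Let $\bar w_\psi$ and $\hat C_\psi$ be the empirical mean and covariance of $W^\psi$ over the pilot groups. Choose $\hat\psi\in\Psi_n$ to minimize $\|\hat C_\psi\|$, and put
$$
\sigma_B^2=\frac{\|\hat C_{\hat\psi}\|+\eta/m}{1-2\eta},\qquad k=(1-3\eta)M,\qquad\hat\lambda_B=\frac{k}{n|B|\sigma_B^2}.
\tag{3.2}
$$
For a discarded box, put $\hat\lambda_B=0$.

3. *Gaussianization.* Apply the rule of Section 2.1 to the vectors $(W^{\hat\psi}-\bar w_{\hat\psi})/\sigma_B$ of the remaining groups. There are at least $(1+\eta)k$ of them. Put $Z_B=Z_0+\sqrt k\,\bar w_{\hat\psi}/\sigma_B$.

Finally, let $\hat\lambda$ equal $\hat\lambda_B$ on $B$. The components of $|B|^{-1/2}U\mathbf 1_B$, over all retained boxes, are orthonormal in $L_2([0,1]^d)$. Complete them to an orthonormal basis. Define the process $Z$ by giving it the coordinates $Z_B$ on these functions and independent standard normal coordinates on all others. The output is the pair $(\hat\lambda,Z)$.

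Step 2 follows the variance minimization of [14] and [8]. Let $\mathcal A$ be the $\sigma$-field generated by the boxes in which the design points fall and by the pilot groups. The function $\hat\lambda$ is $\mathcal A$-measurable.

**Theorem 2 (validity).** *For every partition, every design, every symmetric noise and every target function, there is an $\mathcal A$-measurable function $\tilde f$ with $|\tilde f-f|\le C\omega^2b_B$ on each box $B$ such that*
$$
\mathbb E\bigl\|\mathcal L(Z\mid\mathcal A)-Q_{\tilde f,\hat\lambda}\bigr\|_{\rm TV}\le\frac1n .
\tag{3.3}
$$
*Moreover,*
$$
\mathbb E\bigl\|\mathcal L(Z\mid\mathcal A)-Q_{f,\hat\lambda}\bigr\|_{\rm TV}\le\frac1n+C\omega^3\Bigl(n\sum_{B\in\mathcal B}\mu(B)\,b_B^2\Bigr)^{1/2}.
\tag{3.4}
$$

### 3.2. Efficiency and optimality

We now use the *standard partition* into cubes of side $1/\lfloor(n/\ell^9)^{1/d}\rfloor$. It does not depend on the smoothness. For $f\in\mathbb H(\beta,L)$ with $\beta\le r+1$, it gives
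$$
b_B\le CL(\ell^9/n)^{\beta/d}.
\tag{3.5}
$$
The benchmark for the precision is
$$
\lambda^*(x)=\mu(x)\,I(G_x),\qquad\text{with }0\cdot\infty=0 .
$$

**Condition 1.** The density $\mu$ is continuous and positive on $[0,1]^d$, and $x\mapsto G_x$ is weakly continuous.

The second requirement holds for the noise $\sigma(X)\xi$ whenever $\sigma$ is continuous, whatever the symmetric law of $\xi$. Condition 1 is used only to make the efficiency uniform in $x$. It plays no role in validity.

**Theorem 3 (efficiency).** *Fix $\mu$, $(G_x)$, $0<\beta\le r+1$ and $L>0$. The following limits are uniform over $f\in\mathbb H(\beta,L)$.*

(a) *For almost every $x$ and every $t<\lambda^*(x)$, we have $\mathbb P(\hat\lambda(x)\ge t)\to1$.*

(b) *Under Condition 1, for every continuous $\lambda$ with $\lambda<\lambda^*$ everywhere, we have $\mathbb P(\hat\lambda\ge\lambda\text{ everywhere})\to1$.*

The next result shows that knowledge of the design and the noise would improve neither the precision nor the smoothness threshold.

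**Theorem 4 (optimality).** *Let $\beta,L>0$, and suppose that $\int\lambda^*<\infty$.*

(a) *If $\lambda\ge0$ is bounded and $\delta_n(\lambda)\to0$, then $\lambda\le\lambda^*$ almost everywhere.*

(b) *If $\beta\le d/2$, then $\liminf_n\delta_n(\lambda)>0$ for every constant $\lambda>0$, however small.*

Part (a) is the classical information bound. Part (b) is in the spirit of [5].

## 4. D-adaptive and S-adaptive procedures

### 4.1. Transfer of arbitrary procedures

**Corollary 1.** *Let $d/2<\beta\le r+1$.*

(a) *Consider any loss with values in $[0,1]$ and any decision rule for white noise with known precision. Let $R(f,\lambda)$ be its risk under $Q_{f,\lambda}$. Applied to $(\hat\lambda,Z)$, the rule has risk at most*
$$
\mathbb E\,R(f,\hat\lambda)+n^{-1}+CL\,\omega^3\ell^{9\beta/d}\,n^{1/2-\beta/d}
$$
*for all $f\in\mathbb H(\beta,L)$, all designs and all symmetric noises.*

(b) *Under Condition 1, $\delta_n(\lambda)\to0$ for every continuous $\lambda$ with $0\le\lambda<\lambda^*$. This is achieved by kernels that do not depend on $\mu$, $(G_x)$, $\beta$ or $L$.*

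Part (a) follows from (3.4) and (3.5). For part (b), apply (2.2) on the event $\{\hat\lambda\ge\lambda\}$ and use Theorem 3(b).

**Remark 2.** Suppose that Condition 1 holds and $\int\lambda^*<\infty$. Corollary 1 and Theorem 4 together show that white noise of every continuous precision below $\lambda^*$ can be simulated if and only if $\beta>d/2$.

**Remark 3.** Consider the uniform design and homoscedastic noise $G$ with $I(G)<\infty$. Lower the precision to the observed constant $\min\hat\lambda$. Since $\min\hat\lambda\ge I(G)-o_P(1)$, upper bounds in probability for white noise hold with the noise variance replaced by $1/I(G)+o_P(1)$. This applies, for example, to the sharp constants of adaptive pointwise estimation [19], in the range $\beta>d/2$. It applies equally to tests and confidence sets.

### 4.2. Adaptive confidence bands for all smoothness levels

For $\beta\le d/2$, we use (3.3). By (3.5), the drift $\tilde f$ differs from $f$ by much less than the rate $n^{-\beta/(2\beta+d)}$. Linear estimators computed from $Z$ are therefore Gaussian and have their usual explicit bias, up to a negligible term. This removes the obstacle to confidence bands described in [8].

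Let $\Pi_j$ be the orthogonal projection onto functions that are polynomials of degree at most $r$ on the dyadic cubes of side $2^{-j}$. Fix $\beta_-\in(0,r+1]$, constants $L,c_*>0$ and an integer $j_0\ge0$. Following Giné and Nickl [12] (see also [3]), consider the self-similar classes
$$
\mathbb S(\beta)=\bigl\{f\in\mathbb H(\beta,L):\ \|f-\Pi_jf\|_\infty\ge c_*2^{-j\beta}\text{ for all }j\ge j_0\bigr\}.
$$

**Corollary 2.** *There is a band $\hat f\pm\hat w$, depending only on $\beta_-,L,c_*,j_0,d,r$ and the data, with the following properties.*

(a) *For $n$ larger than a threshold depending only on these parameters,*
$$
\mathbb P\bigl(\|\hat f-f\|_\infty\le\hat w\bigr)\ge1-2/n
$$
*for all $\beta\in[\beta_-,r+1]$, all $f\in\mathbb S(\beta)$, all designs and all symmetric noises.*

(b) *Under Condition 1, for every such $\beta$ and every $0<\lambda_*<\inf\lambda^*$,*
$$
\inf_{f\in\mathbb S(\beta)}\mathbb P\Bigl(\hat w\le C'\Bigl(\frac{\log n}{n\lambda_*}\Bigr)^{\beta/(2\beta+d)}\Bigr)\to1,
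$$
*where $C'$ does not depend on the design or the noise.*

The width has the minimax rate for the supremum norm, with the noise entering through its Fisher information.

## 5. Discussion

1. The reduction goes in one direction, from regression to white noise, and may lose a factor $1-o(1)$ in precision. We do not claim two-sided asymptotic equivalence. If $I(G_x)=\infty$, the precision tends to infinity, but we do not recover the faster polynomial rates that some irregular noises allow [10, 23].

2. Theorem 2 covers anisotropic smoothness. Suppose that $|f(y)-P_x(y)|\le L\sum_j|y_j-x_j|^{\beta_j}$ with $P_x$ of degree at most $r$, and let $1/\bar\beta=\sum_j1/\beta_j$. With boxes of sides about $(\ell^9/n)^{\bar\beta/\beta_j}$, the bound (3.4) tends to zero for $\bar\beta>1/2$. The proof of Theorem 3(b) is unchanged. This choice needs the ratios of the $\beta_j$, and we leave open whether they can be dispensed with.

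3. Zeros of the design density do not affect validity. With the standard partition, however, boxes near such a zero may be discarded. Theorem 2 permits larger boxes there, but we make no efficiency claim at these points.

4. Symmetry serves to make the group statistics nearly unbiased. Theorem 1 applies in any model that provides bounded, nearly unbiased statistics.

5. The transformation is explicit but randomized. We have not optimized the powers of $\log n$, and the present tuning is not meant for moderate sample sizes.

## 6. Proofs of the main results

For a box $B$ with $\mu(B)>0$, write $\mathbb E_B$ for the expectation over i.i.d. observations conditioned to lie in $B$. Let $\theta_B$ attain the minimum in the definition of $b_B$. Since $b_B\le1$ and $U$ is orthonormal, $|\theta_B|\le2$. Put
$$
D_B=\mathbb E_B\frac{UU^\top}{1+Y^2},\qquad C_\psi=\operatorname{Cov}_B(W^\psi),\qquad v_B=\min_{\psi\in\Psi_n}m\|C_\psi\| .
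$$
Let $\mathcal H$ be the countable set consisting of $t\mapsto(1+t^2)^{-1}$ and all $\psi_j^2$ and $\psi_j'$.

### 6.1. Auxiliary results

The following two propositions are proved in the Appendix.

**Proposition 1.** *If $D_B\succeq\eta\,\mathrm{Id}$, then $|\mathbb E_BW^\psi-\theta_B|\le C_0\omega^2b_B+n^{-4}$ for all $\psi\in\Psi_n$, where $C_0$ depends only on $d$ and $r$.*

**Proposition 2.** *Consider a sequence of target functions and boxes $B=B_n$ with $\ell\omega^2b_B\to0$. Suppose that, for a symmetric distribution $G$,*
$$
\mathbb E_B\bigl[UU^\top h(\varepsilon)\bigr]\to\Bigl(\int h\,dG\Bigr)\mathrm{Id}\qquad\text{for all }h\in\mathcal H .
\tag{6.1}
$$
*Then the smallest eigenvalue of $D_B$ stays bounded away from zero, and $\limsup v_B\le1/I(G)$.*

### 6.2. Proof of Theorem 1

Here, constants depend only on $p$. Put
$$
S=\sum_{i\le N}\xi_i,\qquad\vartheta=\sqrt k\,\mathbb EW_1,\qquad\bar V=\mathbb EW_1W_1^\top,\qquad\tau=\Bigl(\frac{\sqrt k}{8p\Gamma}\Bigr)^{1/3}.
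$$
We may assume that $\eta^3\tau^2$ exceeds a large constant, since the claim is otherwise trivial. In particular, $k\ge\Gamma^2$. Let $\mathcal G$ be the event that $N\le(1+\eta)k$ and $V\preceq(1-\eta)\mathrm{Id}$.

*Step 1: unbiasedness.* For $\zeta=s+\mathrm it$ with $s,t\in\mathbb R^p$, put $F(\zeta)=\prod_{i\le N}(1+\zeta\cdot\xi_i)$. The dot product is bilinear. Fourier inversion and a shift of the contour give, for every $s$,
$$
K(z)=(2\pi)^{-p}\int e^{\zeta\cdot\zeta/2-\zeta\cdot z}F(\zeta)\,dt .
\tag{6.2}
$$
We have $|1+\zeta\cdot\xi|^2=1+2s\cdot\xi+(s\cdot\xi)^2+(t\cdot\xi)^2$. The inequality $1+x\le e^x$ and the Poisson generating function yield
$$
\begin{aligned}
|F(\zeta)|^2&\le\exp(2s\cdot S+s^\top Vs+t^\top Vt),\\
\mathbb E|F(\zeta)|^2&=\exp(2s\cdot\vartheta+s^\top\bar Vs+t^\top\bar Vt),
\end{aligned}
\tag{6.3}
$$
as well as $\mathbb EF(\zeta)=e^{\zeta\cdot\vartheta}$. As $\bar V\preceq(1-2\eta)\mathrm{Id}$, Fubini's theorem applies in (6.2). Hence $\mathbb EK=\varphi(\cdot-\vartheta)$.

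*Step 2: tails.* On $\mathcal G$, insert the first line of (6.3) into (6.2) and choose $s=(z-S)/2$. This gives
$$
|K(z)|\le C\eta^{-p/2}e^{|s|^2-s\cdot(z-S)}=C\eta^{-p/2}e^{-|z-S|^2/4}.
\tag{6.4}
$$
In the same way, the Cauchy–Schwarz inequality and the second line of (6.3), with $s=(z-\vartheta)/2$, give
$$
\mathbb E\bigl[|K(z)|\mathbf 1_{\mathcal G^c}\bigr]\le C\eta^{-p/2}\,\mathbb P(\mathcal G^c)^{1/2}e^{-|z-\vartheta|^2/4}.
\tag{6.5}
$$
Each entry of $V$ is a compound Poisson variable. Its mean is the corresponding entry of $\bar V$, and both its jumps and its variance are bounded by $\Gamma^2/k$. Bernstein's inequality for these entries and for $N$ shows that
$$
\mathbb P(\mathcal G^c)\le C\exp(-c\eta^2k/\Gamma^2).
\tag{6.6}
$$

*Step 3: positivity.* Work on $\mathcal G$. Put $y=z-S$ and $\Sigma=\mathrm{Id}-V$, so that $\eta\,\mathrm{Id}\preceq\Sigma\preceq\mathrm{Id}$. With $w_i=\zeta\cdot\xi_i$, write
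$$
F(\zeta)=e^{\zeta\cdot S-\zeta^\top V\zeta/2}R(\zeta),\qquad R(\zeta)=\prod_{i\le N}(1+w_i)e^{-w_i+w_i^2/2}.
$$
Choose $s=\Sigma^{-1}y$ in (6.2). The exponent becomes $-y^\top\Sigma^{-1}y/2-t^\top\Sigma t/2$. Since $K$ is real,
$$
K(z)=\varphi_\Sigma(y)\;\mathbb E_T\operatorname{Re}R(s+\mathrm iT),\qquad T\sim\mathcal N(0,\Sigma^{-1}),
\tag{6.7}
$$
where $\varphi_\Sigma$ is the density of $\mathcal N(0,\Sigma)$.

We need two bounds on $R$. First, $|(1+w)e^{-w+w^2/2}|\le e^{(\operatorname{Re}w)^2}$ for all complex $w$. Therefore $|R(s+\mathrm it)|\le e^{|s|^2}$ for all $t$.

Second, $\sum_i|\xi_i|^3\le\Gamma k^{-1/2}\operatorname{tr}V\le p\Gamma k^{-1/2}$. If $|\zeta|\le\tau$, then $\sum_i|w_i|^3\le1/8$, and in particular each $|w_i|\le1/2$. For $|w|\le1/2$, we have $|\log(1+w)-w+w^2/2|\le|w|^3$. Hence $|\log R|\le1/8$ and $\operatorname{Re}R\ge1/2$.

Now let $|y|^2\le\eta^3\tau^2/32$. Then $|s|^2\le\eta\tau^2/32$, so $|s|\le\tau/2$. Moreover,
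$$
q:=\mathbb P(|T|>\tau/2)\le2^{p/2}e^{-\eta\tau^2/16},
$$
and thus $qe^{|s|^2}\le1/4$. The expectation in (6.7) is at least $(1-q)/2-qe^{|s|^2}>0$. So $K$ is positive in this region. By (6.4), we conclude that on $\mathcal G$,
$$
\int K_-\le C\eta^{-p/2}e^{-c\eta^3\tau^2}.
\tag{6.8}
$$

*Step 4: conclusion.* Since $\int K=1$, the $L_1$-distance between $K_+/\int K_+$ and $K$ is $2\int K_-$. By Step 1, the $L_1$-distance between the density of $Z_0$ and $\varphi(\cdot-\vartheta)$ is at most
$$
2\,\mathbb E\Bigl[\mathbf 1_{\mathcal G}\int K_-\Bigr]+\mathbb P(\mathcal G^c)+\mathbb E\Bigl[\mathbf 1_{\mathcal G^c}\int|K|\Bigr].
$$
The claim follows from (6.5), (6.6) and (6.8), because $\eta^2k/\Gamma^2\ge\eta^3(k/\Gamma^2)^{1/3}$. ∎

### 6.3. Proof of Theorem 2

Condition on the boxes in which the design points fall. The observations in different boxes are then independent, and those within a box are i.i.d.

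For a box with $N_B\ge\ell^8$, let $\mathcal P_B$ be the event that the matrix average in Step 1 is within $\eta$ of $D_B$ in operator norm and that, for all $\psi\in\Psi_n$,
$$
\|\hat C_\psi-C_\psi\|\le\frac\eta{2m},\qquad|\bar w_\psi-\mathbb E_BW^\psi|^2\le\frac\eta{2m}.
\tag{6.9}
$$
All variables involved are bounded by a constant, and $M_0\ge c\ell^6/\omega$. Hoeffding's inequality gives
$$
\mathbb P(\mathcal P_B^c)\le C\omega\exp(-c\ell^2/\omega^3)\le n^{-4}.
$$

Now condition on $\mathcal A$, and let $B$ be a retained box for which $\mathcal P_B$ holds. Write $W=W^{\hat\psi}$ and $\bar w=\bar w_{\hat\psi}$, and regard $\hat\psi$ and $\bar w$ as fixed. By (6.9) and (3.2),
$$
\mathbb E_B(W-\bar w)(W-\bar w)^\top\preceq\bigl(\|\hat C_{\hat\psi}\|+\eta/m\bigr)\mathrm{Id}=(1-2\eta)\sigma_B^2\,\mathrm{Id}.
$$
Also, $|W-\bar w|/\sigma_B\le6\sqrt{m\omega}$ and $k\ge c\ell^6$. Theorem 1 shows that the law of $Z_B$ is within
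$$
C\omega^{p/2}\exp\bigl(-c\,\ell^{4/3}\omega^{-10/3}\bigr)\le n^{-4}
$$
of $\mathcal N(\sqrt k\,\mathbb E_BW/\sigma_B,\mathrm{Id})$.

Since $B$ is retained and $\mathcal P_B$ holds, $D_B\succeq\eta\,\mathrm{Id}$. By Proposition 1, there is a point $\tilde\theta_B$ with
$$
|\tilde\theta_B-\theta_B|\le C_0\omega^2b_B,\qquad|\tilde\theta_B-\mathbb E_BW|\le n^{-4}.
$$
We take the point of the first ball that is nearest to $\mathbb E_BW$. From (3.2),
$$
n|B|\hat\lambda_B=k/\sigma_B^2\le\omega N_B .
\tag{6.10}
$$
Two Gaussian shifts with identity covariance are within half the distance of their means in total variation. Hence the law of $Z_B$ is within $n^{-3}$ of $\mathcal N\bigl((n|B|\hat\lambda_B)^{1/2}\tilde\theta_B,\mathrm{Id}\bigr)$.

For all other boxes, put $\tilde\theta_B=\theta_B$. Define $\tilde f=U^\top\tilde\theta_B$ on each box $B$. Then $|\tilde f-f|\le C\omega^2b_B$ on $B$.

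Under $Q_{\tilde f,\hat\lambda}$, the coordinates on $|B|^{-1/2}U\mathbf 1_B$ have exactly the normal law just displayed. All remaining coordinates are independent standard normals. The vectors $Z_B$ are independent given $\mathcal A$. Summing the errors and the probabilities $\mathbb P(\mathcal P_B^c)$ over at most $n$ boxes proves (3.3).

Finally, by (6.10),
$$
\|Q_{\tilde f,\hat\lambda}-Q_{f,\hat\lambda}\|_{\rm TV}^2\le n\int\hat\lambda(\tilde f-f)^2\le C\omega^5\sum_BN_Bb_B^2 .
$$
Jensen's inequality and $\mathbb EN_B=n\mu(B)$ give (3.4). ∎

### 6.4. Proof of Theorem 3

Call a box *regular* if $n\mu(B)\ge2\ell^8$ and $D_B\succeq3\eta\,\mathrm{Id}$. Chernoff's bound and the estimate of $\mathbb P(\mathcal P_B^c)$ show that, with probability at least $1-1/n$, every regular box satisfies $N_B\ge(1-\eta)n\mu(B)$ and $\mathcal P_B$.

On this event, every regular box is retained, and (6.9) gives $m(1-2\eta)\sigma_B^2\le v_B+2\eta$. Therefore
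$$
\hat\lambda_B\ge\underline\lambda_B:=(1-C\eta)\,\frac{\mu(B)/|B|}{v_B+2\eta}.
\tag{6.11}
$$
Put $\underline\lambda_B=0$ for the other boxes. The numbers $\underline\lambda_B$ are deterministic. By (3.5), $\ell\omega^2b_B\to0$ uniformly over $\mathbb H(\beta,L)$.

(a) Write $\bar h(x)=\int h\,dG_x$. Almost every $x$ is a Lebesgue point of $\mu$ and of all the functions $\mu\bar h$, $h\in\mathcal H$. Fix such an $x$. If $\mu(x)=0$, there is nothing to prove.

Otherwise, let $B_n$ be the cube containing $x$. Then $\mu(B_n)/|B_n|\to\mu(x)$. Since $U$ is bounded and orthonormal,
$$
\mathbb E_{B_n}[UU^\top h(\varepsilon)]=\frac1{\mu(B_n)}\int_{B_n}UU^\top\mu\bar h\ \to\ \bar h(x)\,\mathrm{Id}.
$$
Proposition 2 applies with $G=G_x$, along any sequence of target functions in $\mathbb H(\beta,L)$. As $n|B_n|\ge\ell^9$, the cube $B_n$ is eventually regular, and $\liminf\underline\lambda_{B_n}\ge\lambda^*(x)$. Now use (6.11).

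(b) It suffices to show that, for large $n$, $\underline\lambda_B\ge\sup_B\lambda$ for all cubes and all target functions in the class. If this fails, there is a subsequence of violating target functions and cubes, with the cubes converging to a point $x$. Under Condition 1, $\mu$ and all $\bar h$ are continuous. The argument of (a) then gives $\liminf\underline\lambda_B\ge\lambda^*(x)>\lambda(x)$ along this subsequence. This contradicts the continuity of $\lambda$. ∎

### 6.5. Proof of Theorem 4

For a density $g$ with Fisher information $I$, we use the standard bounds
$$
\int\bigl(\sqrt{g(y-t)}-\sqrt{g(y)}\bigr)^2dy\le\frac{t^2I}4,\qquad\frac12\int|g(y-t)-g(y)|\,dy\le\frac{|t|\sqrt I}2 .
$$

(a) Let $\chi$ be smooth with compact support in $(0,1)^d$. For large $n$, the function $f=\chi/\sqrt n$ belongs to $\mathbb H(\beta,L)$. The Hellinger affinity of $P_f$ and $P_0$ is at least
$$
\Bigl(1-\frac1{8n}\int\chi^2\lambda^*\Bigr)^n\to\exp\Bigl(-\frac18\int\chi^2\lambda^*\Bigr).
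$$
The affinity of $Q_{f,\lambda}$ and $Q_{0,\lambda}$ is $\exp(-\frac18\int\chi^2\lambda)$. Markov kernels do not decrease the affinity, and the affinity is uniformly continuous in total variation. Hence $\int\chi^2\lambda\le\int\chi^2\lambda^*$. As $\chi$ is arbitrary and both functions are integrable, $\lambda\le\lambda^*$ almost everywhere.

(b) Fix a large constant $A$. Divide $[0,1]^d$ into $J$ equal cubes, where $J/(An)\to1$. Let $\chi\ne0$ be smooth with compact support in $(0,1)^d$ and $|\chi|\le1$. Let $\chi_j$ be its copy rescaled to the $j$th cube. For $s\in\{-1,1\}^J$, put
$$
f_s=a\sum_js_j\chi_j,\qquad a=c_0J^{-1/2}.
$$
Since $\beta\le d/2$, we have $a\le c_0J^{-\beta/d}$. Thus all $f_s$ belong to $\mathbb H(\beta,L)$ if $c_0$ is small, independently of $A$.

Draw $s$ uniformly. A decision is a vector $\hat s\in\{-1,1\}^J$. Its gain is $H(J^{-1/2}\sum_j\hat s_js_j)$, where $H(t)=\max(-1,\min(1,t))$.

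In white noise, take $\hat s_j=\operatorname{sign}Z(\chi_j)$. The products $\hat s_js_j$ are i.i.d. signs with mean $(1+o(1))\,a\|\chi\|_2\sqrt{2n\lambda/(\pi J)}$. By the central limit theorem, the expected gain tends to
$$
\mathbb EH\Bigl(\mathcal N(0,1)+c_0\|\chi\|_2\sqrt{2\lambda/(\pi A)}\Bigr).
$$
For large $A$, this is at least $c_1A^{-1/2}$, where $c_1>0$ does not depend on $A$.

In regression, the $s_j$ are independent given the data. Let $m_j$ be their posterior means. We can couple them to independent fair signs so that the $j$th pair differs with probability $|m_j|/2$. Since $H$ is odd and 1-Lipschitz, the posterior gain of any decision is at most $J^{-1/2}\sum_j|m_j|$.

Given the design, $\mathbb E|m_j|$ is the total variation distance between the two possible laws of the responses in the $j$th cube. It is therefore at most the sum of $a\sqrt{I(G_{X_i})}$ over the design points in that cube. The expected gain is at most
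$$
\frac{na}{\sqrt J}\int\mu(x)\sqrt{I(G_x)}\,dx\le(1+o(1))\,\frac{c_0}A\Bigl(\int\lambda^*\Bigr)^{1/2}.
$$
For large $A$, this is less than $c_1A^{-1/2}/2$. On the other hand, regression can reproduce the expected gain of white noise up to $2\delta_n(\lambda)$. Hence $\liminf\delta_n(\lambda)>0$. ∎

### 6.6. Proof of Corollary 2

Put $\lambda_0=\min\hat\lambda$. If $\lambda_0=0$, take $\hat f=0$ and $\hat w=1$. Otherwise, use (2.2) to lower the precision to $\lambda_0$, and call the result $Z'$. Define
$$
\hat f_j=(n\lambda_0)^{-1/2}\sum_eZ'(e)\,e,\qquad t_j=C_2\Bigl(\frac{2^{jd}\ell}{n\lambda_0}\Bigr)^{1/2},
$$
where $e$ runs over an orthonormal basis of the range of $\Pi_j$. Let $J$ be the largest integer with $2^{Jd}\le n/\ell^{10}$.

The operators $\Pi_j$ are uniformly bounded in the supremum norm. Hence $\|f-\Pi_jf\|_\infty\le C_12^{-j\beta}$, with $C_1$ depending only on $L,d,r$. Choose an integer $D$ with $C_12^{-D\beta_-}\le c_*/4$. For $j_0\le j\le J-D$, put
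$$
w_j=\|\hat f_{j+D}-\hat f_j\|_\infty+3t_{j+D}.
$$
Let $\hat\jmath$ minimize $w_j$, and set $\hat f=\hat f_{\hat\jmath+D}$ and $\hat w=w_{\hat\jmath}$.

Choose $C_2$ large. By (3.3) and a Gaussian union bound over at most $2n$ dyadic cubes, the following holds with probability at least $1-2/n$: either $\lambda_0=0$, or
$$
\|\hat f_j-\Pi_j\tilde f\|_\infty\le t_j\qquad\text{for all }j\le J .
$$
In the first case the band covers $f$, so consider the second. Write $a_j=c_*2^{-j\beta}$. By Theorem 2 and (3.5), for $j\le J$ and large $n$,
$$
\|\Pi_j(\tilde f-f)\|_\infty\le CL\,\omega^2\ell^{-\beta_-/d}\,2^{-j\beta}\le a_j/12 .
$$
For $j_0\le j\le J-D$, it follows that
$$
\|\hat f_{j+D}-f\|_\infty\le t_{j+D}+\tfrac13a_j,\qquad\|\hat f_j-f\|_\infty\ge\tfrac{11}{12}a_j-t_j .
$$
Thus $w_j\ge t_{j+D}+\frac7{12}a_j\ge\|\hat f_{j+D}-f\|_\infty$ for all these $j$. This proves (a).

On the same event, $w_j\le C''(2^{-j\beta}+t_j)$, where $C''$ depends only on the parameters of the band. By Theorem 3(b), $\lambda_0\ge\lambda_*$ with probability tending to one. Choose $2^j$ of order $(n\lambda_*/\ell)^{1/(2\beta+d)}$, which is in the permitted range for large $n$. This proves (b). ∎

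## Appendix: Proofs of the auxiliary results

**Proof of Proposition 1.** Write $b=b_B$, and let $c_1>0$ be a small constant. If $b>c_1\omega^{-2}$, the claim follows from $|W^\psi-\theta_B|\le5$. So assume $b\le c_1\omega^{-2}$.

As $|Y-\varepsilon|\le1$, the ratio $(1+Y^2)/(1+\varepsilon^2)$ lies in $[1/3,3]$. Hence $\mathbb E_B[UU^\top/(1+\varepsilon^2)]\succeq(\eta/3)\mathrm{Id}$. For one group, let $\mathcal E$ be the event that
$$
\frac1m\sum_i\frac{U_iU_i^\top}{1+\varepsilon_i^2}\succeq\frac\eta6\,\mathrm{Id}
\tag{A.1}
$$
and
$$
\Bigl|\frac1m\sum_iU_i\arctan\varepsilon_i\Bigr|\le\ell^{-1/3},\qquad\Bigl|\frac1m\sum_iU_i\psi(\varepsilon_i)\Bigr|\le\ell^{-1/3}.
$$
The last two averages are centered by symmetry. Hoeffding's inequality gives
$$
\mathbb P(\mathcal E^c)\le C\exp(-c\ell^{4/3}/\omega^2)\le n^{-4}/5 .
$$
The event $\mathcal E$ is invariant under changing the signs of all $\varepsilon_i$ simultaneously.

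Put $e_i=f(X_i)-U_i^\top\theta_B$, so that $|e_i|\le b$. For $u\in\{0,1\}$, define the convex function
$$
\Lambda_u(\Delta)=\frac1m\sum_i\rho(\varepsilon_i+ue_i-U_i^\top\Delta).
$$
Work on $\mathcal E$. Since $\rho''(t)=(1+t^2)^{-1}$, (A.1) shows that both Hessians are $\succeq c\eta\,\mathrm{Id}$ on the unit ball. Moreover, $|\nabla\Lambda_0(0)|\le\ell^{-1/3}$, and $|\nabla\Lambda_1-\nabla\Lambda_0|\le Cb$ everywhere. The two functions therefore have unique minimizers $\Delta_0,\Delta_1$, which lie in the unit ball and satisfy
$$
|\Delta_0|\le C\omega\ell^{-1/3},\qquad|\Delta_1-\Delta_0|\le C\omega b .
$$

Define
$$
T_u=\Delta_u+\frac1m\sum_iU_i\,\psi(\varepsilon_i+ue_i-U_i^\top\Delta_u).
$$
The vector (3.1) equals $\theta_B+T_1$. Since $\|\psi'\|_\infty\le\omega$,
$$
|T_0|\le C\omega^2\ell^{-1/3},\qquad|T_1-T_0|\le C\omega^2b .
\tag{A.2}
$$
For small $c_1$ and large $n$, this gives $|T_1|\le1$. The projection is then inactive, so $W^\psi=\theta_B+T_1$ on $\mathcal E$.

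The vector $T_0$ is an odd function of $(\varepsilon_1,\dots,\varepsilon_m)$. By the symmetry of the noise given the design, $\mathbb E_B[T_0\mathbf 1_{\mathcal E}]=0$. With (A.2), we obtain
$$
|\mathbb E_BW^\psi-\theta_B|\le C\omega^2b+5\,\mathbb P(\mathcal E^c).\qquad∎
$$

**Proof of Proposition 2.** Put $\kappa=\int(1+t^2)^{-1}dG>0$. By (6.1) and the comparison of $1+Y^2$ with $1+\varepsilon^2$, we have $D_B\succeq(\kappa/4)\mathrm{Id}$ for large $n$. This is the first claim.

Fix $\psi=\psi_j$. For large $n$, it belongs to $\Psi_n$ and the preceding proof applies. Let $\mathcal E'$ be the part of $\mathcal E$ on which the matrix in (A.1) is $\succeq(\kappa/2)\mathrm{Id}$. By (6.1) and Hoeffding's inequality, the complement of $\mathcal E'$ has probability $o(1/m)$.

On $\mathcal E'$, strong convexity gives
$$
|\Delta_0|\le\frac C\kappa\Bigl|\frac1m\sum_iU_i\arctan\varepsilon_i\Bigr| .
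$$
Hence $\|\Delta_0\mathbf 1_{\mathcal E'}\|_{L_4}\le C/(\kappa\sqrt m)$, where $C$ does not depend on $\psi$. Taylor's formula gives
$$
T_0=\frac1m\sum_iU_i\psi(\varepsilon_i)+(\mathrm{Id}-H_m)\Delta_0+O\bigl(\|\psi''\|_\infty|\Delta_0|^2\bigr),
$$
where $H_m=m^{-1}\sum_iU_iU_i^\top\psi'(\varepsilon_i)$.

The first term is centered, and by (6.1), $m$ times its covariance tends to $(\int\psi^2dG)\mathrm{Id}$. Further, $\mathbb E_BH_m\to(\int\psi'dG)\mathrm{Id}$, and $H_m-\mathbb E_BH_m$ has $L_4$-norm $O(m^{-1/2})$. So on $\mathcal E'$, both $(H_m-\mathbb E_BH_m)\Delta_0$ and the remainder have $L_2$-norm $O(1/m)$.

By (A.2) and the assumption on $b_B$, we have $|W^\psi-\theta_B-T_0|=o(m^{-1/2})$ on $\mathcal E'$. Off this event, $|W^\psi-\theta_B|\le5$. Since $\|C_\psi\|^{1/2}\le\sup_{|u|=1}\|u\cdot(W^\psi-\theta_B)\|_{L_2}$, Minkowski's inequality yields
$$
\limsup\sqrt{v_B}\le\Bigl(\int\psi^2dG\Bigr)^{1/2}+\frac C\kappa\Bigl|1-\int\psi'dG\Bigr| .
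$$
By density, this bound holds for every odd $\psi\in C_c^\infty(\mathbb R)$. Definition 1 now gives $\limsup v_B\le1/I(G)$. ∎

The inequalities of Hoeffding, Bernstein and Chernoff used above can be found in [11].
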